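# Dynamic (2+ε)-Approximate Matching in Constant Worst-Case Update Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain a (2+ε)-approximate maximum matching in a fully dynamic general graph in poly(1/ε) worst-case update time, with high probability against an adaptive adversary. Deterministically, we obtain $O_\varepsilon(\log\log n)$ worst-case update time. The previous worst-case bounds were polylogarithmic, and the best deterministic bound was $O_\varepsilon(\log n)$ even with amortization. We also maintain a (2+ε)-approximate vertex cover deterministically in $O(\varepsilon^{-2})$ worst-case update time.

## 1. Introduction

Arar, Chechik, Cohen, Stein and Wajc [1] maintain a (2+ε)-approximate matching under edge insertions and deletions in $O_\varepsilon(\log^3 n)$ worst-case time. They round the fractional matching of Bhattacharya, Henzinger and Nanongkai [2]. Charikar and Solomon [3] independently obtained a polylogarithmic bound. The table lists the best bounds we know for this ratio, with ε fixed.

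| Source | Update time | Worst case? | Type |
|---|---|---|---|
| Arar et al. [1] | $O(\log^3 n)$ | yes | randomized, oblivious adversary |
| Wajc [4] | polylog $n$ | yes | randomized, adaptive adversary |
| Kiss [5] | $O(\log^7 n)$ | yes | deterministic |
| Solomon [6] (ratio 2) | $O(1)$ | no | randomized, oblivious adversary |
| Wajc [4]; Bhattacharya, Kiss, Sidford, Wajc [7] | $O(1)$ | no | randomized, in expectation, adversary sees the output |
| [7] | $O((\log\log n)^2)$ | no | randomized, adaptive adversary, w.h.p. |
| [7] | $O(\log n)$ | no | deterministic |
| **This paper** | $O(1)$ | **yes** | randomized, adaptive adversary, w.h.p. |
| **This paper** | $O(\log\log n)$ | **yes** | deterministic |

**Theorem 1.** For every $0<\varepsilon\le 1/2$, a (2+ε)-approximate maximum matching can be maintained in a fully dynamic $n$-vertex graph in either of the following ways.

- **(a)** Deterministically, in $O(\varepsilon^{-3}\log\log n)+\mathrm{poly}(1/\varepsilon)$ worst-case update time.
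- **(b)** With randomization, in $\mathrm{poly}(1/\varepsilon)$ worst-case update time. The time bound always holds. The probability that the approximation fails at some point in the first $t$ updates is at most $t\cdot n^{-\omega(1)}$, even if the adversary sees the algorithm's entire state.

For (2+ε)-approximate vertex cover, the best deterministic bounds were $O(\varepsilon^{-2})$ amortized, by Bhattacharya and Kulkarni [8], and $O(\varepsilon^{-2}\log n)$ worst case, by Solomon, Uzrad and Zhang [9].

**Theorem 2.** A (2+ε)-approximate minimum vertex cover can be maintained deterministically in $O(\varepsilon^{-2})$ worst-case update time.

The polynomial in Theorem 1 is very large and we have not optimized it. Proposition 6 gives a much simpler algorithm with worst-case time $O(\varepsilon^{-4}\log(1/\varepsilon))$ and a weaker probability guarantee. Deterministic constant time for matching remains open.

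**Approach.** Let μ denote the maximum matching size. There are two main new ingredients.

1. We give a fractional algorithm in which *any* $j$ consecutive updates cost $O_\varepsilon(j+\mu)$ in total (§2). A matching tolerates a delay of εμ updates, so buffering turns this into a constant worst-case bound (§3).
2. We give a deterministic algorithm that splits $m$ edges into $k$ approximately degree-balanced parts in $O(\log\log k)$ linear-time rounds (§5). It yields fast worst-case rounding (§6–7).

Our half-edge ranks descend from the shadow levels of [2]. Periodic recomputation is due to Gupta and Peng [10]. Partitioning weight classes into many sparsifiers, and rounding through successive coarsenings, come from [4, 7].

**Conventions.** We use a word RAM with $\Theta(\log n)$-bit words. The graph is simple and starts empty. Polynomial preprocessing allocates arrays and builds lookup tables.

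We prove ratio $2+O(\varepsilon)$ and then rescale ε. All hidden constants are absolute. We assume that $1/\varepsilon$ is a sufficiently large power of two. We also assume $\varepsilon\ge1/n$, since otherwise the trivial $O(n)$-time maximal matching algorithm suffices. Logarithms are binary.

For a nonnegative edge weighting $x$, write
$$x(v)=\sum_{e\ni v}x_e,\qquad x[U]=\sum_{v\in U}x(v),\qquad \|x\|=\sum_e x_e .$$
For an edge set $P$, define the degrees $d_P(v)$ and $d_P[U]$ in the same way. A *fractional matching* has $x(v)\le1$ for all $v$. It satisfies $\|x\|\le \mathrm{vc}\le2\mu$, where vc is the minimum vertex cover size.

Besides standard concentration inequalities, we use two results.

- **Edmonds [11].** A fractional matching that puts weight at most $(|B|-1)/2$ inside every odd vertex set $B$ is a convex combination of matchings.
- **Duan and Pettie [12].** A matching of size at least $(1-\varepsilon)\mu$ in an $m$-edge graph can be found deterministically in time $O(m\varepsilon^{-1}\log\varepsilon^{-1})$.

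## 2. The fractional algorithm

**Lemma 3.** One can deterministically maintain a fractional matching $x$, with every $x_e\in[\varepsilon/(2n),\varepsilon]$, together with a vertex set $S$ and the edge set $H=\{e:x_e=\varepsilon\}$, such that:

1. $x(v)\ge1-11\varepsilon$ for every $v\in S$.
2. Every edge has an endpoint in $S$ or lies in $H$.
3. Any $j$ consecutive updates, starting from a graph $G$, take $O(j/\varepsilon^2+\mu(G)/\varepsilon)$ total time. The same bound holds for the number of changes to entries of $x$.

In particular, $|S|=O(\mu)$ and $|H|\le2\mu/\varepsilon$.

### State

Define integers
$$\gamma_0=1/\varepsilon,\quad \alpha_0=1/\varepsilon^2,\quad \gamma_{i+1}=\lceil(1+\varepsilon)\gamma_i\rceil,\quad \alpha_{i+1}=\alpha_i+\gamma_i .$$
Let $L$ be least with $\alpha_L\ge n\alpha_0$. Put $a_i=\varepsilon\alpha_i/\alpha_L$ and $g_i=a_{i+1}-a_i$. Then $a_L=\varepsilon$ and $\varepsilon/(2n)\le a_0\le\varepsilon/n$. Since $\gamma_{i+1}-\gamma_i\in[\varepsilon\gamma_i,2\varepsilon\gamma_i]$, induction gives
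$$(1+\varepsilon)g_i\le g_{i+1}\le(1+2\varepsilon)g_i,\qquad \varepsilon a_i\le g_i\le2\varepsilon a_i. \tag{1}$$
These numbers are multiples of a common unit $1/\mathrm{poly}(n)$, so arithmetic is exact.

Each vertex has a *level* $\ell(v)\in\{0,\dots,L\}$, initially $L$. Each edge $e=uv$ has two *ranks* $r_u(e),r_v(e)\in\{0,\dots,L\}$. We keep three invariants.

- **(I1)** $|r_u(e)-r_v(e)|\le1$.
- **(I2)** $r_v(e)\le\ell(v)+1$ for each endpoint $v$.
- **(I3)** Some endpoint $v$, called a *witness*, satisfies $\ell(v)\le r_v(e)\le r_u(e)$, where $u$ is the other endpoint.

Set $x_e=a_{\min(r_u(e),r_v(e))}$ and $S=\{v:\ell(v)<L\}$. Let $W(v)=\sum_{e\ni v}a_{r_v(e)}$. The *imbalance* of $v$ is
$$z(v)=\frac{W(v)+8a_{\ell(v)}-1}{g_{\ell(v)}},$$
except that a negative value is replaced by 0 when $\ell(v)=L$.

### Algorithm

An inserted edge $uv$ receives both ranks equal to $\min(\ell(u),\ell(v))$. A deleted edge is removed. Then, while some vertex $v$ has $|z(v)|\ge8$, we make one of the following moves, where $i=\ell(v)$.

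If $z(v)\le-8$, which implies $i<L$:

- **Raise.** If some edge $e=uv$ has $r_v(e)=i\le r_u(e)$, set $r_v(e)=i+1$. If also $r_u(e)=i<\ell(u)$, set $r_u(e)=i+1$.
- **Level up.** If there is no such edge, set $\ell(v)=i+1$.

If $z(v)\ge8$:

- **Lower.** If some edge $e=uv$ has $r_v(e)=i+1$, set $r_v(e)=i$. If also $r_u(e)=i+2$, set $r_u(e)=i+1$.
- **Level down.** If there is no such edge, set $\ell(v)=i-1$.

At level 0 we have $W(v)+8a_0\le na_1+8a_0<1$, so levels and ranks stay in range.

Each vertex keeps its edges in linked lists indexed by their pair of ranks. We also store $W(v)$, $x(v)$, $S$, $H$ and the list of vertices with $|z(v)|\ge8$. A move then takes $O(1)$ time and changes at most one entry of $x$.

### Proof of Lemma 3

*Invariants.* An insertion satisfies all three. Every move clearly preserves (I1) and (I2). We check (I3).

- After a raise, either both ranks are $i+1$ and $v$ is a witness, or $r_u(e)=i\ge\ell(u)$ and $u$ is a witness.
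- After a lower, $v$ is a witness.
- At a level up, every edge witnessed by $v$ has $r_v(e)=i+1$, as otherwise a raise was available.
- A level down cannot destroy a witness.

*Effect of a move.* Suppose all imbalances are at most $3/\varepsilon$ in absolute value. Then:

- A raise adds 1 to $z(v)$. If it changes $r_u(e)$, then $\ell(u)\ge i+1$, so $z(u)$ increases by at most $g_i/g_{i+1}\le1/(1+\varepsilon)$.
- A lower subtracts 1 from $z(v)$. If it changes $r_u(e)$, then $\ell(u)\ge i+1$ by (I2), so $z(u)$ decreases by at most $g_{i+1}/g_{\ell(u)}\le1$.
- A level up changes $z=z(v)$ to a value in $[z+8,0]$. Before truncation, the new value is $(z+8)g_i/g_{i+1}$.
- A level down changes $z$ to $zg_i/g_{i-1}-8$. This lies in $[0,z-2]$ by (1) and $z\le3/\varepsilon$.

Thus $z(v)$ moves toward 0 by at least 1 without crossing it. At most one other imbalance changes, and by at most 1. Consequently no move increases
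$$\Psi=\sum_v(\lfloor|z(v)|\rfloor-7)_+ .$$

Before an update, $\Psi=0$. By (I2) and (1), the update changes two imbalances by at most $1/\varepsilon+1$ each. By induction over the moves, $\Psi\le2/\varepsilon+2$, and hence every $|z(v)|<8+\Psi\le3/\varepsilon$. This justifies the supposition.

*Number of moves.* Let $\Phi=\sum_v\phi(z(v))$, where
$$\phi(z)=\begin{cases}(1+\varepsilon/2)z,&z\ge0,\\ -z,&z\le0.\end{cases}$$
A raise changes Φ by at most
$$-1+\frac{1+\varepsilon/2}{1+\varepsilon}\le-\frac{\varepsilon}{4}.$$
A lower changes it by at most $-(1+\varepsilon/2)+1=-\varepsilon/2$. A level change decreases it by at least 2. An insertion or deletion increases it by $O(1/\varepsilon)$. Hence $j$ updates cause $O(j/\varepsilon^2+\Phi_0/\varepsilon)$ moves, where $\Phi_0$ is the potential before them.

*State between updates.* Here every $|z(v)|<8$. Therefore
$$x(v)\le W(v)<1-8a_{\ell(v)}+8g_{\ell(v)}<1 .$$
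If $v\in S$ or $z(v)\ne0$, then $W(v)>1-8a_{\ell(v)+1}\ge1-9\varepsilon$. For such a vertex, (I1) and (1) give
$$x(v)\ge W(v)/(1+2\varepsilon)\ge1-11\varepsilon .$$
This proves item 1. Since $\|x\|\le2\mu$, it also shows that only $O(\mu)$ vertices have nonzero imbalance. So $\Phi_0=O(\mu(G))$, which proves item 3.

Finally, an edge with a witness outside $S$ has both ranks equal to $L$. This proves item 2. ∎

**Extracting a cover.** Scan $H$ and increase each edge's weight until one of its endpoints has load 1. Do this in scratch space, and call the resulting fractional matching $x'$. Let $C$ consist of $S$ and the endpoints of edges of $H$ that have load 1. Then $C$ is a vertex cover, and
$$\mu\le|C|\le\frac{2\|x'\|}{1-11\varepsilon}\le(2+O(\varepsilon))\,\mathrm{vc}\le5\mu. \tag{2}$$
This takes $O(1+\mu/\varepsilon)$ time.

## 3. Worst-case time by buffering

Let $G_t$ be the graph after $t$ updates.

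**Lemma 4.** Let $T\ge1/\varepsilon$. Suppose a data structure

- processes any $j$ consecutive updates, starting from $G$, in time $O(T(j+\varepsilon\mu(G)))$, and
- on request outputs a matching and a cover satisfying (2) in time $O(\varepsilon T(\mu+1))$.

Then there is an algorithm with worst-case update time $O(T)$ whose output at each time $t$ is the answer for some $G_s$ with $0\le t-s\le8\varepsilon\mu(G_s)$, patched as follows. Edges deleted after time $s$ leave the matching, and an endpoint of each edge inserted after time $s$ joins the cover.

An update changes μ, vc and the size of each patched answer by at most 1. So constant approximation ratios worsen by only $O(\varepsilon)$.

*Proof.* Phase $i\ge1$ consists of the $\lambda_i$ updates $t_i,\dots,t_{i+1}-1$, where $t_0=0$ and $t_1=1$. During phase $i$ we log incoming updates, advance the structure from $G_{t_{i-1}}$ to $G_{t_i}$, and request an answer. Let $C_i$ be its cover, with $C_0=\emptyset$. We choose
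$$\lambda_i=1+\lfloor\varepsilon|C_{i-1}|/5\rfloor .$$

Put $m_i=\mu(G_{t_i})+1$. By (2),
$$\varepsilon m_{i-1}/10\le\lambda_i\le1+\varepsilon m_{i-1}.$$
Consecutive values $m_i$ are within a factor of 3. This holds for $m_0$ and $m_1$. Inductively, $|m_{i+1}-m_i|\le\lambda_i\le1+3\varepsilon m_i$. This gives both $m_{i+1}\le3m_i$ and $2m_{i+1}\ge m_{i+1}+1\ge(1-3\varepsilon)m_i$.

The work of phase $i$, including erasing an old answer, is therefore $O(T\lambda_i)$. With $O(T)$ steps per update, it finishes by update $\lceil\lambda_i/2\rceil$ of the phase. From that update on, we patch the answer with three logged updates per update. It is current by the end of the phase, and then becomes the output.

While it is the output, its age is at most $\lambda_i+\lambda_{i+1}-2\le4\varepsilon m_i$. The age is an integer. So it is 0 if $\mu(G_{t_i})=0$, and at most $8\varepsilon\mu(G_{t_i})$ otherwise. ∎

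**Proof of Theorem 2.** Apply Lemma 4 to Lemma 3 and (2), with the empty matching and $T=\varepsilon^{-2}$. ∎

Outputs are stored explicitly, as a list and a vertex-indexed array, and are replaced by switching a pointer. If desired, the transformation of [13] limits the matching to $O(1/\varepsilon)$ changes per update, at $O(1/\varepsilon)$ extra worst-case time and $O(\varepsilon)$ extra error.

## 4. Preserving vertex loads suffices

**Lemma 5.** Let $x,S,H$ be as in Lemma 3. Let $y$ be a weighting of $G$ with entries at most ε. Suppose that, for a constant $c$ and all $U\subseteq V$,
$$|y[U]-x[U]|\le c\varepsilon(|U|+\mu).$$
Then $\operatorname{supp}y\cup H$ contains a matching of size $(1/2-O(\varepsilon))\mu$.

*Proof.* Taking $U=\{v:y(v)>1+c\varepsilon\}$ gives
$$\sum_v(y(v)-1-c\varepsilon)_+\le c\varepsilon\mu .$$
So we can remove total weight at most $c\varepsilon\mu$ to make all loads at most $1+c\varepsilon$. Then scale by $(1-\varepsilon)/(1+c\varepsilon)$, and call the result $y'$.

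An odd set of size $b$ contains $y'$-weight at most
$$\min\{(1-\varepsilon)b/2,\ \varepsilon b(b-1)/2\}\le(b-1)/2 .$$
Here the first term is used for $b\ge1/\varepsilon$ and the second otherwise. By Edmonds' theorem, $y'$ is a convex combination of matchings.

Since $x[S]\ge(1-11\varepsilon)|S|$ and $|S|=O(\mu)$, we have $y'[S]\ge|S|-O(\varepsilon\mu)$. Hence some matching in $\operatorname{supp}y$ covers all but $O(\varepsilon\mu)$ vertices of $S$. Extend it greedily by edges of $H$ to a matching $M$. Then $V(M)\cup S$ is a vertex cover, so $\mu\le2|M|+O(\varepsilon\mu)$. ∎

This already gives constant worst-case time. The next proposition is not needed for Theorem 1.

**Proposition 6.** There is a randomized algorithm with worst-case update time $O(\varepsilon^{-4}\log\varepsilon^{-1})$ and the following guarantee. Conditioned on the past, each matching it computes, for a graph with matching number μ, is $(2+O(\varepsilon))$-approximate for as long as it is the output, with probability at least $1-e^{-\mu}$.

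*Proof.* By (I2) and (I3), $x$ takes at most $2|S|+1$ values. Keep an array of edges for each value, and a list of the nonempty arrays.

On a request, cut the array of value $w$ into consecutive blocks of $\max(1,\lfloor\varepsilon^2/w\rfloor)$ edges, the last possibly shorter. There are $O((\mu+1)/\varepsilon^2)$ blocks in total. Independently choose a uniform edge from each block and give it the block's total weight. Call the result $y$.

Blocks with several edges weigh at most $\varepsilon^2$. Hence $\mathbb E\,y(v)=x(v)$ and $\operatorname{Var}y(v)\le\varepsilon^2x(v)$. Let
$$Z=\sum_v(|y(v)-x(v)|-\varepsilon)_+ .$$
Since $(|a|-\varepsilon)_+\le a^2/(4\varepsilon)$, we have $\mathbb EZ\le\varepsilon\mu$.

The choice in one block affects $Z$ by at most four times the block's weight. Over blocks with several edges, the squares of these bounds sum to at most $32\varepsilon^2\mu$. McDiarmid's inequality gives $\Pr[Z>5\varepsilon\mu]\le e^{-\mu}$.

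If $Z\le5\varepsilon\mu$, Lemma 5 applies with $c=5$. Run [12] on $\operatorname{supp}y\cup H$ and apply Lemma 4. ∎

## 5. Fast splitting

Let $Q$ be a power of two and $k=Q^s$, where $s\ge1$ and $Q\ge s/\varepsilon$. For edge sets $P\subseteq F$, define
$$\operatorname{err}(P)=\sum_v\big(|k\,d_P(v)-d_F(v)|-kQ^{13}\big)_+ .$$

**Lemma 7.** A set $F$ of $m\ge k$ edges can be partitioned into $k$ parts with average error at most $3\varepsilon m$, deterministically in time $O(m(1+\log s))$. If $Q\ge\log n$, a randomized algorithm does this in time $O(m)$ with failure probability $n^{-\omega(1)}$.

*Proof.* **One round.** Given an edge set $P$ and $q\ge2$, we partition $P$ into $P_1,\dots,P_q$ in time $O(|P|+q)$ so that
$$|d_{P_c}(v)-d_P(v)/q|\le q^{12}+\xi(P_c,v),\qquad \sum_{c,v}\xi(P_c,v)\le3|P|/q, \tag{3}$$
for some nonnegative numbers ξ.

At each vertex, divide the half-edges into *groups* of exactly $q^{12}$, leaving fewer than $q^{12}$ over. Let $b\le2|P|/q^{12}$ be the total number of groups. If $b=0$, any partition satisfies (3), so assume $b\ge1$.

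Within each group, assign *ports* $1,\dots,q^3$, each to exactly $q^9$ half-edges. Leftover half-edges get port 1. Label each edge by its two ports, ordered by vertex index. There are $q^6$ labels. Let $n_{B,\pi}$ count the half-edges of group $B$ whose edge has label π. Such a half-edge uses one of the two ports of π, so $n_{B,\pi}\le2q^9$.

Compute the matrix
$$K(\pi,\pi')=\sum_Bn_{B,\pi}\,n_{B,\pi'} .$$
This takes $O(q^{12})$ time per group, so $O(|P|)$ in total.

Now color the labels one at a time with $q$ colors. Give each label the color that minimizes its total $K$-weight to earlier labels of that color. This takes $O(q^{12})$ time. Among pairs of distinct labels, at most a $1/q$ fraction of the $K$-weight becomes monochromatic. Let $P_c$ consist of the edges whose label has color $c$.

Let $N_{B,c}$ count the half-edges of $B$ with color $c$. Then
$$\sum_{B,c}N_{B,c}^2\le\sum_\pi K(\pi,\pi)+\frac1q\sum_{\pi,\pi'}K(\pi,\pi')\le2bq^{21}+bq^{23}.$$
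Since $\sum_cN_{B,c}=q^{12}$, this says $\sum_{B,c}(N_{B,c}-q^{11})^2\le2bq^{21}$. By Cauchy–Schwarz,
$$\sum_{B,c}|N_{B,c}-q^{11}|\le\sqrt2\,bq^{11}\le3|P|/q .$$
Let $\xi(P_c,v)$ be the sum of $|N_{B,c}-q^{11}|$ over the groups $B$ at $v$. The leftover half-edges contribute less than $q^{12}$ to the deviation at $v$. This proves (3).

**Recursion.** Start with $k_0=1$ part. Suppose there are $k_{t-1}=k/Q^\rho$ parts, with $\rho\ge1$. Split each of them with $q_t=Q^{\lceil\rho/13\rceil}$, obtaining $k_t=k_{t-1}q_t$ parts. Each round takes $O(m)$ time and multiplies ρ by at most $12/13$. So the number of rounds is at most $s$, and is also $O(1+\log s)$. Note that
$$k_tq_t^{12}=k_{t-1}q_t^{13}\le kQ^{12}.$$

Let $P$ be a final part with ancestors $F=P^0\supseteq P^1\supseteq\cdots$. Telescoping (3) gives
$$|k\,d_P(v)-d_F(v)|\le\sum_tk_t\big(q_t^{12}+\xi(P^t,v)\big)\le kQ^{13}+\sum_tk_t\,\xi(P^t,v).$$
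If $P$ is a uniformly random final part, then $P^t$ is uniform among $k_t$ parts. So the average error is at most
$$\sum_t3m/q_t\le3ms/Q\le3\varepsilon m .$$

**Randomized version.** Put each edge in an independent uniform part. For a vertex of degree $d$ and a part $P$, Bernstein's inequality gives
$$\Pr\big[|d_P(v)-d/k|>\varepsilon d/k+Q^{13}\big]\le2e^{-\varepsilon Q^{13}/3}=n^{-\omega(1)}.$$
By a union bound, every part has error at most $2\varepsilon m$ with probability $1-n^{-\omega(1)}$. ∎

## 6. Dynamic coarsening

Adapting a notion of [7], call $y$ a *coarsening* of $x$ if $\operatorname{supp}y\subseteq\operatorname{supp}x$, all entries of $y$ are at most ε, $\|y\|=O(\|x\|+1)$, and
$$|y[U]-x[U]|=O(\varepsilon)(|U|+\|x\|)\quad\text{for all }U\subseteq V. \tag{4}$$
Only nonempty $U$ matter, so additive errors $O(\varepsilon)$ are absorbed. A composition of a bounded number of coarsenings is a coarsening.

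**Lemma 8.** Let $x$ be any dynamic weighting, initially zero, with nonzero entries in $[1/\Delta,\varepsilon]$. Let $Q\ge\varepsilon^{-1}\log\Delta$ be a power of two. One can deterministically maintain a coarsening $y$ of $x$ whose nonzero entries are at least $Q^{-17}$. Each change to an entry of $x$ causes $O(\varepsilon^{-2})$ changes to $y$ and takes worst-case time
$$O\big(\varepsilon^{-2}+\varepsilon^{-1}\log(2+\log_Q\Delta)\big).$$

If $Q\ge\log n$, randomization reduces the time to $O(\varepsilon^{-2})$. Then (4) fails within the first $t$ changes with probability at most $t\cdot n^{-\omega(1)}$ against an adaptive adversary. All other guarantees always hold.

*Proof.* Entries of $x$ that are at least $Q^{-16}$ are copied to $y$. Round each other entry down by keeping the leading $1+\log(1/\varepsilon)$ bits of its integer representation. This loses at most an ε fraction of its weight and leaves $O(\varepsilon^{-1}\log\Delta)=O(Q)$ distinct values.

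We treat each value $w$ separately. Let $F$ be its edge set, and let $m$ always denote the current size of $F$. A change of $x_e$ is a deletion from one class and an insertion of a fresh edge record into another. Time is measured in updates to $F$.

Let $k=Q^s$ be the largest power of $Q$ with $kw\le Q^{-15}$. Then $kw>Q^{-16}$ and $1\le s\le\log_Q\Delta$, so $Q\ge s/\varepsilon$.

**Step 1: always have a good part available.** We maintain a pointer to an *offered* set whose undeleted edges $P$ satisfy
$$|P|=O(m/k+1),\qquad |k\,d_P[U]-d_F[U]|=O(\varepsilon m+kQ^{13}|U|)\quad\text{for all }U. \tag{5}$$
The size bound will hold even if deleted edges are counted.

Divide time into periods. A period that starts with $F=F_0$, of size $m_0$, lasts $1+\lfloor\varepsilon m_0\rfloor$ updates. During it we prepare the sets to be offered in the next period. We first obtain a private copy of $F_0$ by applying the previous period's log to the previous copy.

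If $m_0<k$, we will offer the empty set. This satisfies (5), since $m=O(k)$ throughout the next period. We also offer the empty set in the first period.

Otherwise, partition $F_0$ by Lemma 7 and compute the error of each part $P$. Only endpoints of $P$ and the at most $2m_0/k$ vertices of degree above $kQ^{13}$ can contribute to this error. So computing all errors takes $O(m_0)$ time. Call a part *usable* if

- its original size is at most $4m_0/k$,
- its original error is at most $12\varepsilon m_0$, and
- at most $20\varepsilon m_0/k$ of its edges have been deleted.

We keep a deletion counter for each part and a list of the usable parts. We bring these up to date by replaying logged updates, as in Lemma 4. Afterwards they cost $O(1)$ per update. Spreading all this work over the period costs $O(\varepsilon^{-1}(1+\log s))$ per update.

Since $\varepsilon m_0\ge1$, this period and the next contain at most $5\varepsilon m_0$ updates. By Markov's inequality, each of the three conditions excludes at most $k/4$ parts. Hence a usable part always exists, and we offer one.

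For a usable part, the deviation in (5) was originally at most $kQ^{13}|U|+12\varepsilon m_0$. Deletions from the part add at most $40\varepsilon m_0$, and changes to $F$ add at most $10\varepsilon m_0$. As $m=\Theta(m_0)$, this proves (5).

**Step 2: change the output gradually.** Independently of the periods, divide time into steps. A step that starts when $|F|=m'$ lasts $1+\lfloor\varepsilon^2m'/k\rfloor$ updates.

Let $r=1/\varepsilon$. During step $j$, we copy the set offered at its start into *slot* $j$, and we erase slot $j-r$. Slots with $j\le0$ are empty, as is $F$ initially. For $e\in F$, set
$$y_e=\varepsilon kw\cdot(\text{number of slots containing }e).$$
When an edge is deleted, we set $y_e=0$ and mark its record dead. Dead records are skipped during copying and erasing. Old partitions and dead records are freed gradually once nothing refers to them.

Suppose the last $r+1$ steps span σ updates. All sizes of $F$ in that span are at most $m+\sigma$. Thus
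$$\sigma\le(r+1)\big(1+\varepsilon^2(m+\sigma)/k\big),$$
which gives $\sigma=O(\varepsilon m/k+1/\varepsilon)$. One update changes $k\,d_P[U]-d_F[U]$ by at most $2k+2$. Since $1/\varepsilon\le Q\le k$, each of the last $r+1$ chosen sets still satisfies (5), with a larger absolute constant.

In particular, a step needs $O(m'/k+1)$ work and output changes. This is $O(\varepsilon^{-2})$ per update.

At any time, $r-1$ slots are complete and two may be partial. Let $y^F$ be the restriction of $y$ to $F$. The complete slots contribute
$$(1-\varepsilon)\,w\,d_F[U]+O\big(\varepsilon wm+kwQ^{13}|U|\big)$$
to $y^F[U]$. The partial slots contribute $O(\varepsilon wm+\varepsilon kw)$. Using $d_F[U]\le2m$ and $kw\le Q^{-15}$, we get
$$|y^F[U]-w\,d_F[U]|=O(\varepsilon wm+Q^{-2}|U|),\qquad \|y^F\|=O(wm+Q^{-15}).$$
Summing over the $O(Q)$ classes proves (4) and $\|y\|=O(\|x\|+1)$. The nonzero entries of $y^F$ lie between $\varepsilon kw>Q^{-17}$ and $(r+1)\varepsilon kw\le\varepsilon$. They are integer multiples of $w$, so arithmetic stays exact.

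**Randomized version.** Use the linear-time algorithm of Lemma 7, and offer the empty set if no part is usable. The size bound in (5) then always holds, and with it every claim except (4).

Each snapshot $F_0$ is fixed before the random bits for its partition are drawn. Whatever the adversary does, each partition therefore fails with conditional probability $n^{-\omega(1)}$. If none fails, the argument above applies to every update sequence. A union bound finishes the proof. ∎

## 7. Removing the last dependence on n

Two applications of Lemma 8 will make all weights at least $(\log n)^{-1/10}$. At that point, the data needed at a vertex fits in one word. In this section assume $1/\varepsilon\le(\log n)^{1/1000}$. In particular, $n$ exceeds any constant we need.

**Lemma 9.** Let $y$ be a dynamic weighting with nonzero entries in $[1/D,\varepsilon]$, where $D\le(\log n)^{1/10}$. With $O(1)$ deterministic worst-case time per change, one can support a request that lists a weighting $y^*$ with $\operatorname{supp}y^*\subseteq\operatorname{supp}y$ in time $O(1+\|y\|/\varepsilon^2)$. Whenever $y$ is a coarsening of a fractional matching $x$, so is $y^*$.

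*Proof.* Let $\tau=\varepsilon^2$, and choose a prime $p\in[D/\varepsilon,2D/\varepsilon]$. Then $p\le(\log n)^{1/5}$. Entries of $y$ above τ are kept in a list and copied to $y^*$. Call the other edges of the support *light*.

**Ports.** Each vertex gives distinct ports from $\{0,\dots,p-1\}$ to as many of its light edges as possible. A freed port passes to a waiting edge, as with the allowable lists of [1]. An edge is *active* if it has a port at both ends. A change to $y$ affects $O(1)$ active edges.

Every inactive light edge touches $U_0=\{v:y(v)\ge1/\varepsilon\}$, and $|U_0|\le2\varepsilon\|y\|$. If $y$ is a coarsening of a fractional matching $x$, then
$$y[U_0]\le|U_0|+O(\varepsilon)(|U_0|+\|x\|)=O(\varepsilon)(\|x\|+1).$$
So we may discard the inactive light edges.

Round each active weight down to $\hat y_e=\tau j_e/p$, with $j_e\in\{0,\dots,p\}$. This loses at most $\tau/p\le\varepsilon y_e$.

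**A small sample space.** Label each active edge by its ports $(a,b)$, ordered by vertex index. A seed $\omega=(\omega_1,\omega_2,\omega_3)\in\mathbb F_p^3$ *selects* the edge if
$$(\omega_1a+\omega_2b+\omega_3)\bmod p<j_e .$$
Let $y^\omega$ give weight τ to each selected edge.

For uniform ω, we have $\mathbb E\,y^\omega=\hat y$, and edges with different labels are selected pairwise independently. A label occurs at most twice at any vertex. Hence $\operatorname{Var}y^\omega(v)\le2\tau\hat y(v)$. Define
$$f_v(\omega)=(p/\tau)^2\Big[(y^\omega(v)-\hat y(v))^2+\tau\,y^\omega(v)\Big],\qquad f=\sum_vf_v .$$
Then $(\tau/p)^2\,\mathbb Ef\le6\tau\|\hat y\|$. A seed that minimizes $f$ therefore has $\|y^\omega\|\le3\|\hat y\|$. By Cauchy–Schwarz, it also satisfies
$$|y^\omega[U]-\hat y[U]|\le\sqrt{6\tau|U|\,\|\hat y\|}\le2\varepsilon(|U|+\|\hat y\|)\quad\text{for all }U.$$
We use this $y^\omega$ as the light part of $y^*$. This gives the required coarsening.

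**Maintaining f.** Each $f_v(\omega)$ is an integer in $[0,2p^4]$. The vector $f_v$ is determined by the triples $(a,b,j_e)$ of the active edges at $v$. These take $O(p\log p)=o(\log n)$ bits, which we store in one word, indexed by port.

Let $h=\lceil4\log\log n\rceil$. The vector $f\bmod2^h$ takes $p^3h=o(\log n)$ bits. A change to $y$ alters $O(1)$ vectors $f_v$. So lookup tables of size $n^{o(1)}$ update $f\bmod2^h$ in constant time.

We also keep an array of $p^3$ exact but possibly outdated values of $f$. After each change we refresh one entry, in cyclic order. Between refreshes, a value moves by $O(p^7)<2^{h-1}$. Its current exact value is therefore determined, in constant time, by the stored value and the current residue.

**Answering a request.** Let $N$ be the number of active edges.

- If $N<\log n$, every value of $f$ is at most $4Np^4<2^h$. The residues are exact, and one table lookup finds a minimizing seed.
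- If $N\ge\log n$, then $p^3\le N/D\le\|y\|$, and we examine all seeds.

To list the selected edges, keep a list of active edges for each triple $(a,b,j)$, and a bit mask of the nonempty lists. This mask has $o(\log n)$ bits. Intersect it with the tabulated mask of triples selected by ω, and enumerate the set bits by table lookup. This takes time $O(1+|\operatorname{supp}y^\omega|)=O(1+\|y\|/\tau)$. ∎

## 8. Proof of Theorem 1

Maintain $x,S,H$ by Lemma 3. Feed the changes of $x$ into Lemma 8, with $\Delta_1=2n/\varepsilon$ and $Q_1$ the least power of two that is at least $\varepsilon^{-1}\log\Delta_1$. Call the result $y_1$. Lemma 8 accepts arbitrary weightings, so it does not matter that $x$ may be infeasible in the middle of an update.

For part (a), use the deterministic version, which costs $O(\varepsilon^{-2}+\varepsilon^{-1}\log\log n)$ per change. For part (b), use the randomized version, which costs $O(\varepsilon^{-2})$. It applies because $Q_1\ge\log n$. This is the only use of randomness.

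*Case 1: $\log n\le\varepsilon^{-1000}$.* Then $Q_1=\mathrm{poly}(1/\varepsilon)$. The support of $y_1$ has at most $Q_1^{17}\|y_1\|\le\mathrm{poly}(1/\varepsilon)(\mu+1)$ edges. Put $y^*=y_1$.

*Case 2: $\log n>\varepsilon^{-1000}$.* Apply the deterministic version of Lemma 8 to $y_1$. Take $\Delta_2=Q_1^{17}\le(\log n)^{18}$, and let $Q_2$ be the least power of two that is at least $(\log n)^{1/200}$. Since $n$ is large, $Q_2\ge\varepsilon^{-1}\log\Delta_2$. Also $\log_{Q_2}\Delta_2=O(1)$, so each change to $y_1$ costs $O(\varepsilon^{-2})$.

The resulting weighting has nonzero entries at least $Q_2^{-17}\ge(\log n)^{-1/10}$. Feed it into Lemma 9, which lists $y^*$ on request.

In both cases $y^*$ is a coarsening of $x$, and it can be listed in time $\mathrm{poly}(1/\varepsilon)(\mu+1)$. On a request, compute the cover (2) and run [12] on $\operatorname{supp}y^*\cup H$. By Lemma 5, this gives a $(2+O(\varepsilon))$-approximate matching. The request takes $\mathrm{poly}(1/\varepsilon)(\mu+1)$ time.

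Let $A$ be the total cost of one change to $x$. Then $A=O(\varepsilon^{-4}+\varepsilon^{-1}\log\log n)$ in part (a), and $A=O(\varepsilon^{-4})$ in part (b). By Lemma 3, any $j$ consecutive graph updates, starting from $G$, cost
$$O\big(A\varepsilon^{-2}(j+\varepsilon\mu(G))\big).$$
Lemma 4 with $T=A\varepsilon^{-2}+\mathrm{poly}(1/\varepsilon)$ gives both worst-case bounds.

Finally, in part (b), the first $t$ updates cause $O(t/\varepsilon^2)=O(tn^2)$ changes to $x$. By Lemma 8, the approximation fails during these updates with probability at most $t\cdot n^{-\omega(1)}$. The time bound and the validity of the matching do not depend on (4), so they always hold. ∎

## References

1. M. Arar, S. Chechik, S. Cohen, C. Stein, D. Wajc. Dynamic matching: reducing integral algorithms to approximately-maximal fractional algorithms. ICALP 2018. arXiv:1711.06625.
2. S. Bhattacharya, M. Henzinger, D. Nanongkai. Fully dynamic approximate maximum matching and minimum vertex cover in $O(\log^3 n)$ worst case update time. SODA 2017. arXiv:1704.02844.
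3. M. Charikar, S. Solomon. Fully dynamic almost-maximal matching: breaking the polynomial worst-case time barrier. ICALP 2018. arXiv:1711.06883.
4. D. Wajc. Rounding dynamic matchings against an adaptive adversary. STOC 2020. arXiv:1911.05545.
5. P. Kiss. Deterministic dynamic matching in worst-case update time. ITCS 2022. arXiv:2108.10461.
6. S. Solomon. Fully dynamic maximal matching in constant update time. FOCS 2016. arXiv:1604.08491.
7. S. Bhattacharya, P. Kiss, A. Sidford, D. Wajc. Near-optimal dynamic rounding of fractional matchings in bipartite graphs. STOC 2024. arXiv:2306.11828.
8. S. Bhattacharya, J. Kulkarni. Deterministically maintaining a (2+ε)-approximate minimum vertex cover in $O(1/\varepsilon^2)$ amortized update time. SODA 2019.
9. S. Solomon, A. Uzrad, T. Zhang. A lossless deamortization for dynamic greedy set cover. FOCS 2024. arXiv:2407.06431.
10. M. Gupta, R. Peng. Fully dynamic (1+ε)-approximate matchings. FOCS 2013. arXiv:1304.0378.
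11. J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. J. Res. Nat. Bur. Standards 69B, 1965.
12. R. Duan, S. Pettie. Linear-time approximation for maximum weight matching. J. ACM 61(1), 2014.
13. N. Solomon, S. Solomon. A generalized matching reconfiguration problem. ITCS 2021.
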